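\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newlist{parts}{enumerate}{1}
\setlist[parts,1]{label=\textup{(\alph*)}}
\newlist{conditions}{enumerate}{1}
\setlist[conditions,1]{label=\textup{(\roman*)}}

\newcommand{\Nat}{\mathbb N}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}
\newcommand{\leT}{\le_{\mathrm T}}
\newcommand{\eqT}{\equiv_{\mathrm T}}

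\begin{document}

\title[The jump and lattices of supersets]{The jump of a computably enumerable degree determines its lattices of supersets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a computably enumerable (c.e.) set $A$, let $\LL^*(A)$ be the lattice of its c.e.\ supersets modulo finite sets. Harrington conjectured that if $A$ is coinfinite and $\mathbf d$ is a c.e.\ degree whose jump computes $A'$, then $\mathbf d$ contains a c.e.\ set $B$ with $\LL^*(B)\cong\LL^*(A)$. We prove this conjecture. The construction allows the two lattices to be taken relative to different oracles. Combining it with a theorem of Cholak and Harrington, we also classify the relativisations of $\EE^*$: the lattices of $X$-c.e.\ sets and of $Y$-c.e.\ sets, modulo finite sets, are isomorphic if and only if $X''\eqT Y''$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
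\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A computably enumerable (c.e.) set has a place in two structures, the lattice $\EE$ of all c.e.\ sets and the Turing degrees. Much of the work on $\EE$ since Post \cite{Post} asks how far the first place determines the second. Post proposed studying the complement of a c.e.\ set $A$. The lattice-theoretic information about this complement is recorded in $\LL^*(A)$, the lattice of c.e.\ supersets of $A$ modulo finite sets. We write $\EE^*$ for $\LL^*(\emptyset)$. Say that a lattice \emph{occurs} in a c.e.\ degree $\mathbf d$ if it is isomorphic to $\LL^*(B)$ for some coinfinite c.e.\ set $B\in\mathbf d$. This paper is about which lattices occur in which degrees.

The classical answers all involve the jump. Martin \cite{Martin} showed that the two-element lattice occurs in exactly the high degrees. By results of Lachlan \cite{LachlanMax} and Shoenfield \cite{Shoenfield}, a lattice with no co-atoms occurs in $\mathbf d$ exactly when $\mathbf d$ is not low$_2$. Cholak and Harrington \cite{CH02} showed that whenever $\mathbf a''>\mathbf b''$, some lattice occurs in $\mathbf a$ but not in $\mathbf b$; see \cite[Sec.\,1]{CDH}.

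Theorems that move a lattice into a prescribed degree are known at the two ends of the jump hierarchy. At the bottom, Soare \cite{Soare82} proved that $\LL^*(A)\cong\EE^*$ for every coinfinite low c.e.\ set $A$. His hypothesis was weakened by Maass \cite{Maass} and by Cholak \cite{Cholak}. At the top, Cholak, Downey and Stob \cite{CDS} proved that the lattice of any coinfinite c.e.\ set occurs in $\mathbf 0'$, and Cholak \cite{Cholak} proved that it occurs in every high degree. The following conjecture, recorded in \cite[Sec.\,1]{CDH}, says that these are the extreme cases of a single principle.

\begin{conjecture}[Harrington]\label{conj}
If $A$ is a coinfinite c.e.\ set and $\mathbf d$ is a c.e.\ degree with $\deg(A)'\le\mathbf d'$, then $\LL^*(A)$ occurs in $\mathbf d$.
\end{conjecture}

We prove the conjecture. In place of $A'$ it is enough to compute the \emph{weak jump} of the complement of $A$,
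\[
 H(A)=\{e : W_e\not\subseteq A\}.
\]
This set is c.e.\ in $A$, and so is computable from $A'$.

\begin{theorem}\label{thm:harrington}
Let $A$ and $D$ be c.e.\ sets, with $A$ coinfinite and $H(A)\leT D'$. Then there is a c.e.\ set $B\eqT D$ such that $\LL^*(B)\cong\LL^*(A)$.
\end{theorem}

It follows that any property of $\LL^*(A)$ at all, first-order or not, gives rise to a class of degrees that can be described by the jump.

\begin{corollary}\label{cor:spectra}
For every class $\mathcal K$ of lattices there is an upward closed class $\mathcal J$ of degrees such that for each c.e.\ degree $\mathbf d$, some member of $\mathcal K$ occurs in $\mathbf d$ if and only if $\mathbf d'\in\mathcal J$. In particular, the same lattices occur in any two c.e.\ degrees with the same jump.
\end{corollary}

Our second result concerns relativisation. Let $\EE^*_X$ be the lattice of $X$-c.e.\ sets modulo finite sets. How does its isomorphism type depend on $X$? Lachlan \cite{LachlanLattice} showed that it is not constant, and Feiner \cite{Feiner} showed that it always changes when $X$ is replaced by $X'$. Hammond obtained further non-isomorphism results in \cite{Hammond93}. In \cite{Hammond97} he proved that $\EE^*_X$ and $\EE^*_Y$ are \emph{effectively} isomorphic if and only if $X'\eqT Y'$. For arbitrary isomorphisms, the complete invariant is one jump higher.

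\begin{theorem}\label{thm:oracles}
For all sets $X$ and $Y$, $\EE^*_X\cong\EE^*_Y$ if and only if $X''\eqT Y''$.
\end{theorem}

The ``only if'' direction is deduced from a theorem of Cholak and Harrington \cite{CH03} on splits of c.e.\ sets. The ``if'' direction and Theorem~\ref{thm:harrington} both come from the following statement, in which $\LL^*_X(A)$ is the lattice of $X$-c.e.\ supersets of $A$ modulo finite sets, and $H^X(A)=\{e:W^X_e\not\subseteq A\}$.

\begin{theorem}\label{thm:main}
Suppose that $X''\eqT Y''$. Let $A$ be a coinfinite $X$-c.e.\ set and let $D$ be a $Y$-c.e.\ set such that $H^X(A)\leT(Y\oplus D)'$. Then there is a coinfinite $Y$-c.e.\ set $B$ such that
\[
 Y\oplus B\eqT Y\oplus D\qquad\text{and}\qquad \LL^*_Y(B)\cong\LL^*_X(A).
\]
\end{theorem}

Theorem~\ref{thm:harrington} is the case $X=Y=\emptyset$.

The starting point for this work was the paper of Cholak, Downey and Greenberg \cite{CDG}, who showed that every coinfinite low$_2$ c.e.\ set has an atomless hyperhypersimple superset. (Section~\ref{sec:oracles} shows how Theorem~\ref{thm:main} applies to such sets.) They identify timing as the obstacle to building isomorphisms. One has to capture elements outside $A$ while they lie in a given Boolean combination of c.e.\ sets, and an element may leave that combination while one waits for evidence that it is outside $A$. For Harrington's conjecture there are two further obstacles. The set $A$ is arbitrary, so $\emptyset''$ need not know which c.e.\ sets are infinite outside $A$. And $D$ need not be high, so we cannot count on permission to put our mistakes into $B$.

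Our construction does not wait for evidence about individual elements. It acts at once, and is allowed to \emph{remove} elements from the sets that it builds. These sets are nevertheless c.e., because for each of them the removals happen before a computable deadline. Thus only the behaviour of elements after long computable delays matters. We show that enough information about this behaviour is computable from $H(A)$, and so can be approximated by $D$.

Several ingredients are borrowed. States and the covering relation between them come from Soare \cite{Soare74}. The principle that a state which is emptied on one side must be emptied on the other comes from the $\Delta_3$ automorphism method of Harrington and Soare \cite{HS} and Cholak \cite{Cholak}, although we use neither a tree of strategies nor an extension theorem. The clocks below are modelled on the proof of the Owings splitting theorem \cite{Owings}. Our ripe balls are a weakening of the $A$-true balls of \cite{CDG}, and we follow that paper in presenting $\Delta_3$ guessing through nondecreasing sequences. The proof of Theorem~\ref{thm:main} assumes only textbook facts, for which see \cite{SoareBook}.

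%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transferring a lattice of supersets}\label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Theorem~\ref{thm:main}. Fix $X$, $Y$, $A$ and $D$ as in its statement, an $X$-computable enumeration $(A_s)$ of $A$, and a $Y$-computable enumeration $(D_s)$ of $D$. Write $H=H^X(A)$. Note that $X'\leT H\leT X''$. ``Almost all'' means all but finitely many.

\subsection{Discussion}

We work on two copies of $\Nat$, whose elements are called \emph{$A$-balls} and \emph{$B$-balls}. An $A$-ball is \emph{true} if it is not in $A$, and a $B$-ball is \emph{true} if it is not in $B$. The $A$-side of the construction is computable in $X$ and the $B$-side is computable in $Y$. Put $U_e=W_e^X$ and $V_e=W^Y_e$. We build sets $\widehat V_e$ of $A$-balls and sets $\widehat U_e$ of $B$-balls so that
\begin{equation}\label{eq:map}
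 A\cup U_e\ \longmapsto\ B\cup\widehat U_e,\qquad A\cup\widehat V_e\ \longmapsto\ B\cup V_e
\end{equation}
induces the isomorphism.

The \emph{state} of a ball records which of these sets contain it. If no true ball comes to rest in some state on one side, then the other side must move its balls out of that state, and we need to show that there is somewhere to move them to. We do this by experiment. On the side where nothing rests, we put a true ball into the state and hold it there. The opponent has to move it, and this move shows the other side a way out. On the $A$-side the experiments are run by \emph{requests}, and on the $B$-side by \emph{tickets}.

A request cannot recognise a true ball. It may keep taking balls that later enter $A$, and miss all the true ones. We arrange that a request which fails in this way misses only balls that pass before a computable deadline. A ball that has outlasted the deadlines of the first few failing requests is called \emph{ripe}. The $B$-side imitates only ripe balls. An unripe ball may therefore reach a state for which no way out has been found, and in that case we remove it from some of the sets $\widehat V_e$.

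The tickets form a sequence computable from $Y\oplus D$, and a $B$-ball stays out of $B$ exactly as long as a ticket holds it. This controls the degree of $B$. Each ticket carries a finite approximation to the behaviour of the ripe balls, and steers its ball according to that approximation. A move may cost some accuracy, and we will have to show that these losses do not accumulate.

\subsection{Setup}

Several of the definitions below refer to the outcome of the construction, which in turn uses indices for the objects being defined. The construction makes sense for arbitrary indices. We obtain the right ones from the recursion theorem in \S\ref{sec:fixed}.

\subsubsection{States}

A \emph{state} of length $n\le\omega$ is a pair $p=(\sigma_p,\tau_p)$ of subsets of $\{e:e<n\}$. The length $|p|=n$ is part of the data. The letters $\lambda,\mu,\nu$ denote states of finite length. For $m\le|p|$, the prefix $p\rest m$ is obtained by intersecting both parts with $\{e:e<m\}$. We write $\mu\preceq p$, and say that $p$ \emph{extends} $\mu$, if $\mu$ is a prefix of $p$. For states of equal length, let
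\[
 p\sqsubseteq q\quad\Longleftrightarrow\quad \sigma_p\subseteq\sigma_q\ \text{ and }\ \tau_p\supseteq\tau_q .
\]
If $\mu\preceq p$, then a \emph{$\sigma$-exit of $p$ from $\mu$} is a state obtained from $p$ by adding to $\sigma_p$ one new number $e<|\mu|$. A \emph{$\tau$-exit} is defined in the same way, using $\tau_p$.

Ball $s$ is put in play on each side at stage $s$. The $A$-balls stay in play forever, and a $B$-ball leaves play when it enters $B$. At each stage, before we move any balls, we \emph{observe} the states of the balls in play. These states have length $\omega$.
\begin{itemize}
\item The observed state of an $A$-ball $x$ at stage $s$ is $p_s(x)$. Its $\sigma$-part is $\{e<x:x\in U_{e,s}\}$, and we control its $\tau$-part.
\item The observed state of a $B$-ball $y$ at stage $s$ is $q_s(y)$. Its $\tau$-part is $\{e<y:y\in V_{e,s}\}$, and we control its $\sigma$-part.
\end{itemize}
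A true ball \emph{rests in $\mu$} if its observed state extends $\mu$ at almost all stages.

\subsubsection{The questions}

\begin{definition}
A state $\lambda$ is \emph{supplied} if there are infinitely many $B$-balls $y$, true or not, such that $q_s(y)\rest|\lambda|\sqsubseteq\lambda$ for some $s$. A state $p$ is \emph{legal} if $p\rest(e+1)$ is supplied for every $e\in\tau_p$.
\end{definition}

The state of length $0$ is supplied. Both notions are preserved by taking prefixes and by enlarging the $\sigma$-part, and every supplied state is legal. Let $\nu^\circ$ be the shortest prefix of $\nu$ that has the same $\tau$-part as $\nu$. If $\nu$ is legal then $\nu^\circ$ is supplied.

\begin{definition}
A state $\mu$ is \emph{$A$-dead} if no true $A$-ball $x\ge|\mu|$ rests in $\mu$. It is \emph{$B$-dead} if no true $B$-ball $y\ge|\mu|$ rests in $\mu$. It is a \emph{trap} if it is dead in at least one of these senses and none of its proper prefixes is. A trap is an \emph{$A$-trap} if it is $A$-dead, and a \emph{$B$-trap} otherwise.
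\end{definition}

Let $F(n)$ code the table which says, for each state of length $n$, whether it is supplied, and whether it is an $A$-trap, a $B$-trap or neither. We choose the coding so that for each $n$, every number codes a table of this form. Being $A$-dead is $\Pi_2(X)$, while being $B$-dead and being supplied are $\Pi_2(Y)$. So $F$ is total and computable from $X''\eqT Y''$.

\subsubsection{$\Delta_3$ guessing}

We use a computable pairing bijection with $\langle a,b\rangle\ge a,b$, and write $(\langle a,b\rangle)_0=a$.

\begin{lemma}\label{lem:guess}
Let $Z$ be an oracle. From an index of a partial $Z''$-computable function $f$ we can effectively obtain a total $Z$-computable function $w_s(n,r)$, nonincreasing in $s$, such that the following hold for each $n$ in the domain of $f$.
\begin{parts}
\item There are a number $g$ with $(g)_0=f(n)$ and a nondecreasing $Z$-computable function $h$ such that for almost all $r$, we have $w_s(n,r)=g$ for all $s\ge h(r)$.
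\item For each $J$, for almost all $r$, for all $s$: if $w_s(n,r)<J$ then $(w_s(n,r))_0=f(n)$.
\end{parts}
\end{lemma}

\begin{proof}
The graph of $f$ is $\Sigma_3(Z)$. So there are uniformly $Z$-computable nondecreasing sequences $\ell(n,g)=(\ell_s(n,g))_{s\in\Nat}$ such that $f(n)=a$ if and only if $\ell(n,\langle a,b\rangle)$ is unbounded for some $b$. Let $w_s(n,r)$ be the least $g<r$ with $\ell_s(n,g)>r$, or $r$ if there is none.

For (a), let $g$ be least with $\ell(n,g)$ unbounded, and let $h(r)$ be the least $s$ with $\ell_s(n,g)>r$. The conclusion holds once $r$ exceeds $g$ and the limits of the sequences $\ell(n,g')$ for $g'<g$. The conclusion of (b) holds once $r$ exceeds $J$ and the limits of those sequences $\ell(n,g')$, $g'<J$, which are bounded.
\end{proof}

The $A$-side applies the lemma to $Z=X$ and $f=F$. The $B$-side applies it to $Z=Y$ and a function $f=G$, defined in \eqref{eq:G} below, whose first coordinate is $F$. Both sides use the following terms, each with its own function $w$.

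We call the parameter $r$ a \emph{rank}. The \emph{weights} of rank $r$ at stage $s$ are the numbers $w_s(n,r)$ for $n\le r$. Its \emph{opinion} on level $n$ is $(w_s(n,r))_0$, a guess at $f(n)$. The rank is \emph{settled} at stage $s$ if its weights never change after $s$. Every rank eventually settles. It is \emph{$j$-correct} at stage $s$ if $j\le r$ and its opinion on level $n$ equals $f(n)$ for all $n\le j$.

Through its opinions, rank $r$ \emph{believes} certain states of length at most $r$ to be supplied, or to be traps of one kind or the other. If all elements of $\tau_p$ are below $r$, it believes that $p$ is legal when it believes that $p\rest(e+1)$ is supplied for all $e\in\tau_p$. The \emph{apparent trap} of $p$ is the shortest prefix of $p$ that is believed to be a trap, if there is one. It is an apparent $A$-trap or $B$-trap according to this belief. If $p$ extends a trap $\mu$ and the rank is $|\mu|$-correct, then $\mu$ is the apparent trap of $p$, and it appears to be of the right kind.

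\subsubsection{Requests and ripe balls}

Fix a computable list $(\nu_r,S_r)_{r\in\Nat}$ of the pairs $(\nu,S)$ with $S\subseteq\{i:i<|\nu|\}$, in which every pair appears infinitely often and $|\nu_r|\le r$. We call the number $r$ a \emph{request} for the pair $(\nu_r,S_r)$, and we also use $r$ as its rank. An $A$-ball $x$ starts with no owner, and may later be \emph{taken} by a request $r\le x$, which becomes its \emph{owner}. The rank of $x$ is its owner if it has one, and is $x$ otherwise.

A request $r$ is \emph{fed} at stage $s$ if at the start of that stage it owns a ball outside $A_s$ which it took at a stage when its weights were the same as at $s$. Its \emph{clock} $c_s(r)$ is the last stage $s'\le s$ at which it was not fed. The request is \emph{stuck} if $\lim_s c_s(r)=\infty$.

A request $r$ is \emph{redundant} at stage $s$ if some $r'<r$ is a request for the same pair and has the same opinions as $r$, at stage $s$, on all levels $n\le|\nu_r|$. The \emph{principal} request for $(\nu,S)$ is the least request for this pair that is $|\nu|$-correct once it has settled. Given a correct index for $F$, it exists by Lemma~\ref{lem:guess}(a), and it is redundant at only finitely many stages.

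\begin{definition}\label{def:wants}
A request $r$ \emph{wants} an $A$-ball $x$ at stage $s$ if:
\begin{conditions}
\item $r\le x\le c_s(r)$, and $x\le c_s(r')$ for all $r'\in S_r$;
\item $\nu_r\sqsubseteq p_s(x)\rest|\nu_r|$;
\item $r$ is not redundant, and believes that $\nu_r$ is legal; and
\item $x$ is not owned by a request $r'\le r$.
\end{conditions}
\end{definition}

\begin{definition}
An $A$-ball $x$ is \emph{$j$-ripe} at stage $s\ge x$ if $x$ is true, $x\ge j$, and $x\le c_s(r)$ for every stuck request $r<j$. Let $\PP_j$ be the set of states $\nu$ of length $j$ such that $\nu\sqsubseteq p_s(x)\rest j$ for some $x$ and $s$ with $x$ being $j$-ripe at $s$. A state $q$ with $|q|\ge j$ is \emph{$j$-safe} if $q\rest j\in\PP_j$.
\end{definition}

A $j$-ripe ball stays $j$-ripe. Every state is $0$-safe, and a $(j+1)$-safe state is $j$-safe. If $q$ is $j$-safe and $q'\rest j\sqsubseteq q\rest j$, then $q'$ is $j$-safe. In particular, the opponent's moves on the $B$-side preserve $j$-safety.

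The next function measures how much safety is used up by leaving a trap. Let $t(0)=0$, and let $t(l+1)$ be the least $J>t(l)$ with the following property:
\begin{quote}
for every $A$-trap $\mu$ with $|\mu|\le l$, every legal $\nu\in\PP_J$ that extends $\mu$ has a $t(l)$-safe $\sigma$-exit from $\mu$.
\end{quote}
We will prove that $t$ is total. Note that $t(l)\ge l$. The function guessed by the $B$-side is
\begin{equation}\label{eq:G}
 G(n)=\langle F(n),t(2n)\rangle .
\end{equation}

\subsubsection{Tickets}

We will see that $j\mapsto\PP_j$ is computable from $H$, and hence from $(Y\oplus D)'$. From an index for this reduction, the limit lemma gives sets $\PP^k_j$ of states of length $j$, computable from $Y\oplus D$ uniformly in $j$ and $k$, with $\lim_k\PP^k_j=\PP_j$. We use time-bounded approximations, so that the sets $\PP_j^k$ are defined whatever the index. The \emph{$k$-accuracy} of a state $q$ is
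\[
 a_k(q)=\max\bigl\{j\le\min\{k,|q|\} : q\rest i\in\PP^k_i\text{ whenever }1\le i\le j\bigr\}.
\]

We define \emph{ticket $k$} by recursion on $k$. It consists of the sets $\PP^k_j$ for $j\le k$, and possibly a \emph{target}. The target is the first $\nu$, in a fixed computable list of all finite states, such that
\begin{itemize}
\item $a_k(\nu)=|\nu|$, and
\item there is no ticket $k'<k$ with target $\nu$ such that the weights of rank $|\nu|$ are the same at stages $k'$ and $k$.
\end{itemize}
If there is no such $\nu$ then the ticket has no target. The first condition implies $|\nu|\le k$, so the sequence of tickets is computable from $Y\oplus D$. The rank of a ticket with target $\nu$ is $|\nu|$. Since ranks settle, each state is the target of only finitely many tickets.

Fix a procedure that computes tickets $0,\dots,k$ from $Y\oplus D$, and that queries $D(0),\dots,D(k)$ in doing so. Ticket $k$ is \emph{valid} at stage $s\ge k$ if this procedure halts within $s$ steps with oracle $Y\oplus D_s$. At that stage the construction uses the contents so computed. A ticket that is valid at stage $s-1$ is \emph{cancelled} at stage $s$ if $D_s$ and $D_{s-1}$ differ on a number queried by its computation. Each ticket is cancelled finitely often and is eventually always valid. A valid ticket that is never again cancelled has its correct contents. Outside the description of the construction, the target of a ticket means its correct target.

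Finally, we single out the moments at which a ticket may take a ball. Let $|\lambda|\le s$, and suppose that $y$ is the largest $B$-ball observed at stage $s$ with $q_s(y)\rest|\lambda|\sqsubseteq\lambda$. If $y$ is larger than all $\lambda$-records of earlier stages, we call it the \emph{$\lambda$-record of stage $s$}. There are infinitely many $\lambda$-records if and only if $\lambda$ is supplied.

\subsection{Construction}

\subsubsection*{The $A$-side}

At stage $s$ we put ball $s$ in play with empty $\tau$-part, observe the states $p_s(x)$, and calculate the clocks. Then for each $x\le s$ we perform the first of the following actions that applies, if any does.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A:take} \emph{Taking.} Some request wants $x$. The least such request $r$ takes $x$, and we replace the $\tau$-part of $x$ by $\tau_{\nu_r}$.
\item\label{A:repair} \emph{Repair.} The rank of $x$ does not believe that $p_s(x)$ is legal. Let $e$ be the least element of the $\tau$-part for which $p_s(x)\rest(e+1)$ is not believed to be supplied. We remove all numbers $\ge e$ from the $\tau$-part.
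\item\label{A:exit} \emph{Exit.} According to the rank $r$ of $x$, the state $p_s(x)$ has an apparent $B$-trap $\mu$, and for some $m$ with $|\mu|\le m\le r$, the state $p_s(x)\rest m$ has a $\tau$-exit $\nu$ from $\mu$ which is believed to be legal. We choose the largest such $m$ and the first such $\nu$, and replace the $\tau$-part of $x$ by $\tau_\nu$.
\end{enumerate}
The $\tau$-part of a ball always consists of numbers below its rank, so these instructions make sense.

\subsubsection*{The $B$-side}

A ticket holds at most one ball at a time. At stage $s$ we carry out all of the following steps, in order.
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item\label{B:cancel} Every ball held by a ticket that is cancelled at stage $s$ is enumerated into $B$, and is no longer held. We put ball $s$ in play with empty $\sigma$-part, observe the states $q_s(y)$, and determine the records.
\item\label{B:take} We go through the valid tickets $k$ in increasing order. Suppose that $k$ has a target $\nu$ and holds no ball, and that there is a $\nu^\circ$-record $y\ge k$ of stage $s$ which is not held by a smaller ticket. Then $k$ takes $y$ (from its previous holder, if any), and we replace the $\sigma$-part of $y$ by $\sigma_\nu$.
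\item\label{B:steer} Consider each ball $y$ that is held by a ticket $k$ and was not taken at this stage. Let $r$ be the rank of $k$. Suppose that according to $r$, the state $q_s(y)$ has an apparent $A$-trap $\mu$. Among the $\sigma$-exits of $q_s(y)$ from $\mu$, if there are any, let $q'$ be the first one of greatest $k$-accuracy. If
\[
 a_k(q')\ge\max\{|\mu|,\,w_s(|\mu|,r)\},
\]
then we move $y$ to the state $q'$.
\item\label{B:dump} If ball $s$ is not held by a ticket, we enumerate it into $B$.
\end{enumerate}
Just after a ball is taken in \ref{B:take}, its $\sigma$-part equals $\sigma_\nu$ and its $\tau$-part contains $\tau_{\nu^\circ}=\tau_\nu$.

\subsection{Verification}

\subsubsection{Finite action}

The first two lemmas hold whichever indices the construction uses.

\begin{lemma}\label{lem:Abasic}
\leavevmode
\begin{parts}
\item Each $A$-ball is acted on only finitely often, and its state converges.
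\item Each request takes only finitely many true balls.
\item A request is not stuck if and only if, at some stage at which it is settled, it takes a true ball that it never loses.
\item The map $j\mapsto\PP_j$ is computable from $H$, uniformly in the indices used.
\end{parts}
\end{lemma}

\begin{proof}
(a) The owner of $x$ can only decrease. So from some stage on, the owner, the $\sigma$-part and the weights of the rank of $x$ are constant. Both \ref{A:repair} and \ref{A:exit} produce a state that is believed to be legal, so from then on \ref{A:repair} applies at most once. Action \ref{A:exit} adds a number below $|\mu|$ and removes only numbers $\ge|\mu|$. It therefore increases the characteristic string of the $\tau$-part lexicographically, and this string has bounded length.

(b) We use induction on $r$. If $r$ is not stuck then its clock is bounded, and it takes finitely many balls altogether. Suppose that $r$ is stuck. It takes finitely many balls before it settles. Any true ball that it takes afterwards must later be taken by a smaller request, as otherwise it would feed $r$ forever. By induction there are finitely many such balls.

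(c) A ball as described feeds the request forever. Conversely, a request that is not stuck takes finitely many balls, so one of them feeds it at infinitely many stages. This ball is true and is never lost. It was taken when the weights had their final values, and since weights are monotone, the request was then settled.

(d) The set of balls ever taken by $r$ is $X$-c.e., uniformly in $r$. By (b), we can use $H$ to find a bound on its true elements. Then $X'$ decides whether one of the balls below this bound is as in (c). So the set of stuck requests is computable from $H$. Given the stuck requests below $j$, the statement $\nu\in\PP_j$ says that a certain $X$-c.e.\ set, whose index we know, contains a true ball. This is decided by $H$.
\end{proof}

\begin{lemma}\label{lem:Bbasic}
\leavevmode
\begin{parts}
\item Each ticket takes only finitely many balls. If its target is legal, then it eventually holds one true ball forever.
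\item Each true $B$-ball has a last holder, which has its correct contents from the time it takes the ball, and the state of the ball converges. For each $N$, almost all true $B$-balls have a last holder whose number and rank both exceed $N$.
\item $B\leT Y\oplus D$. If $B$ is coinfinite, then $D\leT Y\oplus B$.
\end{parts}
\end{lemma}

\begin{proof}
(a) By induction, consider a stage after which ticket $k$ is always valid and never cancelled, and no smaller ticket takes a ball. From then on $k$ loses no ball, so it takes at most one. If its target $\nu$ is legal then there are infinitely many $\nu^\circ$-records. Almost all of them are at least $k$ and are not held by smaller tickets, so $k$ does not remain without a ball.

(b) A true ball $y$ is held at the end of every stage $s\ge y$, and its holder can only decrease. Its last holder is not cancelled after taking it. From then on both parts of its state can only grow, and both are bounded. For the last assertion, each ticket is the last holder of at most one true ball, and only finitely many tickets have any given rank.

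(c) Ball $y$ is only ever held by tickets $k\le y$. Using $Y\oplus D$ we find a stage $s>y$ after which none of these is cancelled. If $y$ has not entered $B$ by the end of stage $s$, it never will.

Conversely, given $n$, use $B$ to find $n+1$ true balls, and let $s$ exceed all of them. At the end of each stage from $s$ on, one of these balls is held by a ticket $k\ge n$. If $n$ entered $D$ at the next stage, that ticket would be cancelled and its ball would enter $B$. So $D(n)=D_s(n)$.
\end{proof}

\subsubsection{The fixed point}\label{sec:fixed}

The construction uses three indices: one for $F$ relative to $X''$, one for $G$ relative to $Y''$, and one for $j\mapsto\PP_j$ relative to $(Y\oplus D)'$. Regard them as the three sections of a single oracle program $i$. For every $i$, both sides of the construction run through all their stages.

By Lemma~\ref{lem:Abasic}(d), and using fixed reductions witnessing $X''\eqT Y''$, $H\leT X''$ and $H\leT(Y\oplus D)'$, we can compute from $i$ a program $i'$ whose three sections, with the respective oracles, compute the objects $F$, $G$ and $(\PP_j)$ that result from running the construction with $i$. Here $G$ may be partial. By the recursion theorem there is an $i$ such that $i$ and $i'$ compute the same partial function relative to every oracle. We fix this $i$.

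Now $\lim_k\PP^k_j=\PP_j$ for all $j$, and the conclusions of Lemma~\ref{lem:guess} hold on the $A$-side at every level. We may not use those conclusions on the $B$-side until we have shown that $t$ is total.

\subsubsection{Leaving $A$-traps}

The next lemma is the purpose of ripeness. It shows that a request for a safe state cannot be stuck, and that the ball which it captures is itself ripe.

\begin{lemma}\label{lem:sigmaexit}
Let $q$ be a legal state of length $\omega$ which is $J$-safe for all $J$, and which extends an $A$-trap $\mu$. Then for every $j\ge|\mu|$, $q$ has a $j$-safe $\sigma$-exit from $\mu$.
\end{lemma}

\begin{proof}
Let $\nu=q\rest j$, let $S$ be the set of stuck requests below $j$, and let $r$ be the principal request for $(\nu,S)$. Recall that $r\ge j$.

Suppose that $r$ is stuck. Choose $J>r$ so large that no request $r'\le r$ ever takes a true ball $x\ge J$, and that from stage $J$ on, $r$ is $j$-correct and not redundant. Since $q$ is $J$-safe, there are $s\ge x\ge J$ such that $x$ is $J$-ripe at stage $s$ and $q\rest J\sqsubseteq p_s(x)\rest J$. The requests in $S\cup\{r\}$ are stuck and are below $J$, so their clocks at stage $s$ are at least $x$. The remaining conditions of Definition~\ref{def:wants} hold by the choice of $J$ and $x$ and the legality of $\nu$. So $r$ wants $x$ at stage $s$, and some request $r'\le r$ takes $x$. This is a contradiction.

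Hence $r$ is not stuck. By Lemma~\ref{lem:Abasic}(c), at some stage $s$ at which it is settled, $r$ takes a true ball $x$ that it never loses. By Definition~\ref{def:wants}(i) and the choice of $S$, the ball $x$ is $j$-ripe from stage $s$ on. At the end of stage $s$ its $\tau$-part is $\tau_\nu$ and its $\sigma$-part contains $\sigma_\nu$. Its rank is $j$-correct from then on. So as long as its observed state extends $\mu$, we do not act on it: its state is believed to be legal, and its apparent trap is an $A$-trap.

Since $\mu$ is $A$-dead and $x\ge|\mu|$, there is a first stage $s'>s$ with $\mu\not\preceq p_{s'}(x)$. The $\tau$-part of $p_{s'}(x)$ is still $\tau_\nu$. So its $\sigma$-part contains $\sigma_\nu\cup\{e\}$ for some $e<|\mu|$ which is not in $\sigma_\nu$. Adding $e$ to $\sigma_q$ gives a $\sigma$-exit $q'$ with $q'\rest j\sqsubseteq p_{s'}(x)\rest j$, and $q'$ is $j$-safe.
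\end{proof}

\begin{corollary}
The function $t$ is total.
\end{corollary}

\begin{proof}
Suppose that $t(l)$ is defined and $t(l+1)$ is not. There are finitely many $A$-traps of length at most $l$. So for one of them, say $\mu$, there are arbitrarily long legal states $\nu\in\PP_{|\nu|}$ which extend $\mu$ and have no $t(l)$-safe $\sigma$-exit from $\mu$. These properties pass to prefixes of length at least $t(l)$. By K\"onig's lemma there is a state $q$ that contradicts Lemma~\ref{lem:sigmaexit} for $j=t(l)$.
\end{proof}

So $G$ is total, and Lemma~\ref{lem:guess} applies on the $B$-side as well. We next show that the losses of accuracy are bounded. A move that loses much accuracy has to be an exit from a short trap, and a ball can make only a few of those.

\begin{lemma}\label{lem:safe}
For each $R$, almost all true $B$-balls have a $t(R)$-safe final state.
\end{lemma}

\begin{proof}
Let $J=t(2R)$. Let $y$ be a true ball, let $k$ be its last holder, and let $r$ be the rank of $k$. For almost all $y$:
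\begin{conditions}
\item $k\ge r\ge J$, and $\PP^k_j=\PP_j$ for all $j\le J$;
\item $q_s(y)\rest J$ is supplied, and so legal, for all $s\ge y$;
\item for all $n<J$ and all $s$, if $w_s(n,r)<J$ then $(w_s(n,r))_0=G(n)$.
\end{conditions}
Here (i) and (iii) follow from Lemmas~\ref{lem:Bbasic}(b) and~\ref{lem:guess}(b), and (ii) holds because an unsupplied state is observed on only finitely many balls. Fix such a $y$. By (i), for $j\le J$, a state has $k$-accuracy at least $j$ if and only if it is $j$-safe.

The target of $k$ has $k$-accuracy $r\ge J$. So just after $k$ takes $y$ for the last time, the state of $y$ is $J$-safe. The opponent's later moves preserve $j$-safety for every $j$. Consider a later move \ref{B:steer}, made at stage $s$ for an apparent trap $\mu$ of length $n$. If $\max\{n,w_s(n,r)\}\ge J$, then the resulting state is $J$-safe. Otherwise call the move \emph{short}. For a short move, (iii) shows that $\mu$ really is an $A$-trap, and that
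\[
 t(2n)\le G(n)\le w_s(n,r)<t(2R).
\]
So $n<R$. Each short move adds a new number below $R$ to the $\sigma$-part, from which nothing is removed any more. Hence there are at most $R$ short moves.

We claim that whenever exactly $i$ short moves have been made, the state of $y$ is $t(2R-i)$-safe. Only the short moves need to be checked. Suppose that the claim holds just before the $(i+1)$st short move, and put $l=2R-i-1$. Then $l\ge R>n$. The state of $y$ is $t(l+1)$-safe, and by (ii) its prefix of length $t(l+1)$ is legal. By the definition of $t$, it has a $t(l)$-safe $\sigma$-exit from $\mu$. We choose an exit of greatest $k$-accuracy, so the exit we choose is $t(l)$-safe too. This proves the claim, and the lemma follows since $i\le R$.
\end{proof}

\begin{lemma}\label{lem:Atrap}
Only finitely many true $B$-balls rest in any given $A$-trap.
\end{lemma}

\begin{proof}
Let $\mu$ be an $A$-trap of length $n$. By Lemma~\ref{lem:guess}(a) there is a $g$ such that almost every rank $r$, once settled, is $n$-correct and has $w_s(n,r)=g$. Let $l=\max\{n,g\}$. For almost all true balls $y$, the last holder $k$ of $y$ has such a rank, $k\ge t(l)$, and $\PP^k_j=\PP_j$ for all $j\le t(l)$. Moreover, for almost all true $y$ the final state $q$ of $y$ is $t(l+1)$-safe, by Lemma~\ref{lem:safe}, and $q\rest t(l+1)$ is supplied.

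Suppose that such a ball rests in $\mu$. Then $q$ has a $t(l)$-safe $\sigma$-exit from $\mu$, and the $k$-accuracy of this exit is at least $t(l)\ge\max\{n,g\}$. So \ref{B:steer} moves $y$ after it has reached its final state, which is impossible.
\end{proof}

\subsubsection{Leaving $B$-traps}

Say that a property of pairs $(x,s)$ holds \emph{late} if there is an $X$-computable function $h$ such that for almost all true $A$-balls $x$, the property holds for all $s\ge h(x)$. A finite conjunction of properties that hold late also holds late.

\begin{lemma}\label{lem:late}
For each $j$, the following hold late.
\begin{parts}
\item $x$ is $j$-ripe at stage $s$.
\item Every rank that $x$ ever has is $j$-correct at stage $s$.
\item $p_s(x)\rest j$ is legal.
\end{parts}
\end{lemma}

\begin{proof}
For (a), wait until the clocks of the finitely many stuck requests below $j$ have reached $x$.

For (b), Lemma~\ref{lem:guess}(a) gives a number $r_0$ and a nondecreasing $X$-computable $h$ such that each rank $r\ge r_0$ is $j$-correct from stage $h(r)$ on. By Lemma~\ref{lem:Abasic}(b), for almost all true $x$, every rank of $x$ lies between $r_0$ and $x$.

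For (c), consider $x$ at the end of a stage at which (b) holds. If it was not taken at this stage, then its rank believes that its state is legal. If it was taken by $r$, then $r$ believes that $\nu_r$ is legal, the $\tau$-part of $x$ is $\tau_{\nu_r}$, and its $\sigma$-part contains $\sigma_{\nu_r}$. In both cases the prefix of length $j$ of its state is legal, by $j$-correctness. Before the next observation only the $\sigma$-part can grow, and this preserves legality.
\end{proof}

\begin{lemma}\label{lem:target}
Every $\nu\in\PP_j$ is the target of some ticket $k$ such that rank $j$ on the $B$-side is settled at stage $k$.
\end{lemma}

\begin{proof}
Suppose not. For all large $k$ we have $a_k(\nu)=j$, and rank $j$ is settled at stage $k$. Any ticket $k'$ with target $\nu$ comes before the rank has settled, so by monotonicity its weights at $k'$ and at $k$ differ. Thus $\nu$ satisfies both conditions for being the target of $k$, for all large $k$. The states that precede $\nu$ in our list are targets of only finitely many tickets. So $\nu$ is the target of some large $k$, a contradiction.
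\end{proof}

\begin{lemma}\label{lem:tauexit}
Let $\mu$ be a $B$-trap and let $m\ge|\mu|$. The following holds late: if $\mu\preceq p_s(x)$, then $p_s(x)\rest m$ has a legal $\tau$-exit from $\mu$.
\end{lemma}

\begin{proof}
Let $\nu$ be an extension of $\mu$ of length $m$ such that ``$\nu\not\preceq p_s(x)$'' does not hold late. As there are finitely many states of length $m$, it suffices to show that $\nu$ has a legal $\tau$-exit from $\mu$.

Let $j\ge m$ be so large that rank $j$ on the $B$-side is $|\mu|$-correct once settled. By Lemma~\ref{lem:late} there are $x$ and $s$ such that $\nu\preceq p_s(x)$, the ball $x$ is $j$-ripe at stage $s$, and $\lambda=p_s(x)\rest j$ is legal. Then $\lambda\in\PP_j$. Let $k$ be a ticket with target $\lambda$ as in Lemma~\ref{lem:target}. By Lemma~\ref{lem:Bbasic}(a), at some stage $u\ge k$ this ticket takes a true ball $y_j\ge k\ge j$ that it holds forever.

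At the end of stage $u$, the $\sigma$-part of $y_j$ is $\sigma_\lambda$ and its $\tau$-part contains $\tau_\lambda$. Rank $j$ is already settled. So as long as the observed state of $y_j$ extends $\mu$, its apparent trap is a $B$-trap, and we do not move it. Since $\mu$ is $B$-dead, there is a first stage $u'>u$ with $\mu\not\preceq q_{u'}(y_j)$. The $\sigma$-part of $q_{u'}(y_j)$ is still $\sigma_\lambda$. So its $\tau$-part contains $\tau_\lambda\cup\{e\}$ for some $e<|\mu|$ which is not in $\tau_\lambda$. That is,
\[
 q_{u'}(y_j)\rest m\sqsubseteq\nu'
\]
for some $\tau$-exit $\nu'$ of $\nu$ from $\mu$. One exit $\nu'$ arises for infinitely many $j$. Since $y_j\ge j$, this exit is supplied, and so it is legal.
\end{proof}

\begin{lemma}\label{lem:Btrap}
Only finitely many true $A$-balls rest in any given $B$-trap.
\end{lemma}

\begin{proof}
Let $\mu$ be a $B$-trap. Apply Lemma~\ref{lem:late}(b) with $j=|\mu|$ and Lemma~\ref{lem:tauexit} with $m=|\mu|$. For almost all true balls that rest in $\mu$, the condition of \ref{A:exit} holds at all large stages. Such a ball would be acted on infinitely often, contrary to Lemma~\ref{lem:Abasic}(a).
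\end{proof}

\subsubsection{The sets are enumerable}

Let $\widehat V_e$ be the set of true $A$-balls whose final $\tau$-part contains $e$. Let $\widehat U_e$ be the set of true $B$-balls whose final $\sigma$-part contains $e$.

\begin{lemma}\label{lem:Vce}
For each $e$, the set $A\cup\widehat V_e$ is $X$-c.e.
\end{lemma}

\begin{proof}
We show that the property ``$e$ is not removed from the $\tau$-part of $x$ at stage $s$'' holds late. This suffices. If $h$ is a witness then, for almost all $x$, we have $x\in A\cup\widehat V_e$ if and only if either $x\in A$, or $e$ is in the $\tau$-part of $p_s(x)$ for some $s\ge h(x)$. We consider the three actions in turn.

If \ref{A:take} removes $e$, then $|\nu_r|\le e$ by Definition~\ref{def:wants}(ii). There are finitely many pairs $(\nu,S)$ with $|\nu|\le e$, so fix one. Let $r^*$ be its principal request, settled at stage $s^*$. Choose $r_0>r^*$ and a nondecreasing $X$-computable $h$ such that each rank $r\ge r_0$ is $|\nu|$-correct from stage $h(r)$ on. At a stage $s\ge\max\{s^*,h(x)\}$, every request $r$ for $(\nu,S)$ with $r_0\le r\le x$ is redundant, because it agrees with $r^*$. So none of them takes $x$ at such a stage. The requests below $r_0$ take only finitely many true balls.

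If \ref{A:repair} removes $e$, then the rank of $x$ does not believe that $p_s(x)\rest(e+1)$ is legal. This cannot happen when (b) and (c) of Lemma~\ref{lem:late} hold for $j=e+1$.

If \ref{A:exit} removes $e$, then in the notation of that action, $|\mu|\le m\le e<r$. By the maximality of $m$, no $\tau$-exit of $p_s(x)\rest(e+1)$ from $\mu$ is believed to be legal. If $r$ is $(e+1)$-correct, then $\mu$ really is a $B$-trap, and none of these exits is legal. By Lemma~\ref{lem:late}(b), and by Lemma~\ref{lem:tauexit} applied to the finitely many $B$-traps of length at most $e$, it holds late that this does not happen.
\end{proof}

\begin{lemma}\label{lem:Uce}
For each $e$, the set $B\cup\widehat U_e$ is $Y$-c.e.
\end{lemma}

\begin{proof}
Suppose that $e$ is removed from the $\sigma$-part of $y$ at stage $s$. Then $y$ is taken by a ticket whose target at that stage is some $\nu$, and $y$ is the $\nu^\circ$-record of stage $s$. Since $q_s(y)\rest|\nu^\circ|\sqsubseteq\nu^\circ$, no number below $|\nu^\circ|$ is removed. So $y$ is the $\lambda$-record of stage $s$ for some $\lambda$ with $|\lambda|\le e$.

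There are finitely many such $\lambda$. Those that are not supplied have no records after some fixed stage. For each one that is supplied, we can wait for a $\lambda$-record larger than $y$, after which $y$ is never a $\lambda$-record. So there is a $Y$-computable function $h$ such that $e$ is not removed from the $\sigma$-part of $y$ at any stage $s\ge h(y)$. We conclude as in Lemma~\ref{lem:Vce}.
\end{proof}

\subsubsection{The isomorphism}

\begin{lemma}\label{lem:match}
For every $\nu$, infinitely many true $A$-balls rest in $\nu$ if and only if infinitely many true $B$-balls rest in $\nu$.
\end{lemma}

\begin{proof}
By the definition of traps and Lemmas~\ref{lem:Atrap} and~\ref{lem:Btrap}, on each side only finitely many true balls rest in any given trap. Suppose that on one side only finitely many true balls rest in $\nu$, and let $n\ge|\nu|$ exceed all of them. Every extension of $\nu$ of length $n$ is dead on that side, and so extends a trap. Since the states of true balls converge, every true ball that rests in $\nu$, on either side, rests in one of finitely many traps.
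\end{proof}

Applied to the state of length $0$, this lemma shows that $B$ is coinfinite. So $Y\oplus B\eqT Y\oplus D$, by Lemma~\ref{lem:Bbasic}(c).

By Lemmas~\ref{lem:Vce} and~\ref{lem:Uce}, the sets $A\cup U_e$ and $A\cup\widehat V_e$ are exactly the $X$-c.e.\ supersets of $A$, and the sets $B\cup\widehat U_e$ and $B\cup V_e$ are exactly the $Y$-c.e.\ supersets of $B$. Let $C_0$ and $C_1$ be two sets on the first list, and let $\widehat C_0$ and $\widehat C_1$ correspond to them under \eqref{eq:map}. There is a finite set of finite states such that, up to finite differences, $C_0\smallsetminus C_1$ consists of the true $A$-balls resting in these states, and $\widehat C_0\smallsetminus\widehat C_1$ consists of the true $B$-balls resting in the same states. By Lemma~\ref{lem:match}, $C_0\subseteq^*C_1$ if and only if $\widehat C_0\subseteq^*\widehat C_1$. Hence \eqref{eq:map} induces an isomorphism from $\LL^*_X(A)$ onto $\LL^*_Y(B)$. This completes the proof of Theorem~\ref{thm:main}, and so of Theorem~\ref{thm:harrington}.

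For Corollary~\ref{cor:spectra}, let $\mathcal J$ be the upward closure of the set of jumps of those c.e.\ degrees in which a member of $\mathcal K$ occurs.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Other oracles}\label{sec:oracles}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Theorem~\ref{thm:oracles}.

\subsection{Building the isomorphisms}

\begin{lemma}\label{lem:absorb}
Suppose that $X''\eqT Y''$, that $A$ is a coinfinite $X$-c.e.\ set, and that $H^X(A)\leT Y'$. Then $\LL^*_X(A)\cong\EE^*_Y$. In particular, if $X''\eqT Y''$ and $X'\leT Y'$, then $\EE^*_X\cong\EE^*_Y$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:main} with $D=\emptyset$. The set $B$ is coinfinite and $Y$-computable, so a $Y$-computable bijection between its complement and $\Nat$ shows that $\LL^*_Y(B)\cong\EE^*_Y$. For the second statement take $A=\emptyset$, noting that $H^X(\emptyset)\eqT X'$.
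\end{proof}

For example, if $A$ is a coinfinite low$_2$ c.e.\ set, then both statements apply with $X=\emptyset$ and $Y=A$. They give $\LL^*(A)\cong\EE^*_A\cong\EE^*$, the isomorphism conjectured by Soare and discussed in \cite{CDG}.

To remove the assumption that $X'$ and $Y'$ are comparable, we use a standard combination of coding into columns and forcing the jump.

\begin{lemma}\label{lem:zigzag}
If $X''\eqT Y''$, then there is a set $Q$ such that
\[
 Q'\eqT(X'\oplus Q)'\eqT(Y'\oplus Q)'\eqT X''.
\]
\end{lemma}

\begin{proof}
We build $Q$ as the union of binary strings $\eta_n$, starting with the empty string. At step $n$, call an extension $\eta$ of $\eta_n$ \emph{admissible} if $\eta(\langle i,m\rangle)=X''(i)$ whenever $i<n$ and $|\eta_n|\le\langle i,m\rangle<|\eta|$. If $n=2e$, ask whether $\Phi_e^{X'\oplus\eta}(e)$ converges for some admissible $\eta$. If $n=2e+1$, ask the same question with $Y'$ in place of $X'$. Let $\eta_{n+1}$ be an admissible proper extension of $\eta_n$, chosen to give convergence if this is possible.

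The construction and the answers are computable from $X''$. Every initial segment of $Q$ that extends $\eta_n$ is admissible at step $n$, so the answers determine $(X'\oplus Q)'$ and $(Y'\oplus Q)'$. Finally, $X''(i)=\lim_m Q(\langle i,m\rangle)$ for all $i$, so $X''\leT Q'$.
\end{proof}

Suppose that $X''\eqT Y''$, and let $Q$ be as in the lemma. By Friedberg's jump inversion theorem there are sets $X_1$, $X_2$ and $X_3$ whose jumps have the degrees of $X'\oplus Q$, $\emptyset'\oplus Q$ and $Y'\oplus Q$, respectively. Then
\[
 X'\leT X_1',\qquad X_2'\leT X_1',\qquad X_2'\leT X_3',\qquad Y'\leT X_3',
\]
and the double jumps of all five sets have the same degree. Four applications of Lemma~\ref{lem:absorb} give $\EE^*_X\cong\EE^*_Y$.

\subsection{Recovering the double jump}

A \emph{split} of a c.e.\ set $C$ is a c.e.\ set $S\subseteq C$ such that $C\smallsetminus S$ is c.e. Call two splits of $C$ \emph{equivalent} if their symmetric difference is computable. The computable sets are the complemented elements of the lattice, so isomorphisms preserve both notions. In what follows we do not distinguish between a set and its class modulo finite sets.

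\begin{theorem}[Cholak and Harrington \cite{CH03}]\label{thm:CH}
Let $C$ be a c.e.\ set and let $\Psi$ be an automorphism of $\EE^*$. There is a function $h\leT\emptyset''$ such that whenever $W_i$ is a split of $C$, the set $W_{h(i)}$ is a split of $\Psi(C)$ which is equivalent to $\Psi(W_i)$.
\end{theorem}

In the language of \cite{CH03}, the isomorphism from $\mathcal S_{\mathcal R}(C)$ to $\mathcal S_{\mathcal R}(\Psi(C))$ induced by $\Psi$ is $\Delta^0_3$; see also \cite[Sec.\,2]{CH08}. The theorem is stated there for automorphisms of $\EE$, and every automorphism of $\EE^*$ is induced by one of these \cite{Soare74}. We use the theorem relativised to $Y$.

Let $\Theta\colon\EE^*_X\to\EE^*_Y$ be an isomorphism. On the $X$-side, identify $\Nat$ computably with $\mathbb Z\times\Nat\times\Nat$, and let
\begin{gather*}
 C=\{(z,e,x):x\in W^X_e\},\\
 S_n=\{(z,e,x)\in C:z=n\},\qquad T=\{(z,e,x)\in C:z=e\}.
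\end{gather*}
The sets $S_n$ and $T$ are splits of $C$. For $n\in\Nat$, the set $S_n\cap T$ is $X$-computable if and only if $W^X_n$ is.

The shift $(z,e,x)\mapsto(z+1,e,x)$ induces an automorphism $\pi$ of $\EE^*_X$ which fixes $C$ and sends $S_n$ to $S_{n+1}$. So $\Psi=\Theta\pi\Theta^{-1}$ is an automorphism of $\EE^*_Y$ which fixes $\Theta(C)$ and sends $\Theta(S_n)$ to $\Theta(S_{n+1})$. Let $h\leT Y''$ be given by Theorem~\ref{thm:CH} for $\Psi$ and $\Theta(C)$. Let $i_0$ be an index of $\Theta(S_0)$, and let $i_{n+1}=h(i_n)$. Since $\Psi$ preserves equivalence, induction shows that $W^Y_{i_n}$ is a split of $\Theta(C)$ equivalent to $\Theta(S_n)$.

A $Y$-computable subset of $\Theta(C)$ meets the split $\Theta(T)$ in a $Y$-computable set. Therefore
\begin{align*}
 W^X_n\text{ is $X$-computable}&\iff\Theta(S_n)\cap\Theta(T)\text{ is $Y$-computable}\\
 &\iff W^Y_{i_n}\cap\Theta(T)\text{ is $Y$-computable}.
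\end{align*}
The last condition on $n$ is c.e.\ in $Y''$. The first is $\Sigma_3(X)$-complete under computable many-one reductions (see \cite[Ch.\,IV]{SoareBook}). So $X''$ and its complement are both c.e.\ in $Y''$, that is, $X''\leT Y''$. By symmetry $Y''\leT X''$. This completes the proof of Theorem~\ref{thm:oracles}.

\medskip

Theorem~\ref{thm:oracles} suggests asking whether the double jump also controls the lattices that occur in a c.e.\ degree. Highness has to be treated separately, since the two-element lattice does not occur in a high$_2$ degree that is not high. Our results leave the remaining case open.

\begin{question}
Suppose that $A$ is a coinfinite c.e.\ set which is not high, and that $\mathbf d$ is a c.e.\ degree with $\deg(A)''\le\mathbf d''$. Must $\LL^*(A)$ occur in $\mathbf d$?
\end{question}

\end{document}
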